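\documentclass[12pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{a4wide,amssymb,amscd,mathrsfs,hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{example}[thm]{Example}

\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\J}{\mathrm J}
\newcommand{\M}{\mathscr M}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\m}{\mathfrak m}
\newcommand{\A}{\mathcal A}
\newcommand{\E}{\mathcal E}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\IC}{\mathrm{IC}}
\newcommand{\pH}{{}^p\!H}
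\newcommand{\ptau}{{}^p\tau}
\newcommand{\eps}{\varepsilon}
\newcommand{\id}{\mathrm{id}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\res}{\mathrm{res}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\coker}{coker}

\begin{document}

\title[A decomposition theorem and Kirwan surjectivity]{A decomposition theorem for symplectic quotients by compact groups and Kirwan surjectivity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\M_0=\J^{-1}(0)/G$ be the symplectic quotient of a Hamiltonian $G$-manifold $M$, where $G$ is any compact Lie group and the momentum map $\J$ is proper. We prove that the complex of sheaves on $\M_0$ which computes $H^*_G(\J^{-1}(0))$ is a direct sum of shifted intersection complexes. No K\"ahler structure and no condition on the stabilizers is assumed. It follows that the Kirwan map $H_G^*(M)\to IH^*(\M_0)$ is surjective, as conjectured by Kiem and Woolf. It also follows that the image of the resolution Kirwan map contains an isometric copy of $IH^*(\M_0)$, which in turn contains the image of the singular cohomology $H^*(\M_0)$. This strengthens a theorem of Delarue, Ramacher and Schmitt and extends it from the circle to all compact groups. The exact obstruction to Kirwan surjectivity for singular cohomology is shown to be the kernel of $H^*(\M_0)\to IH^*(\M_0)$. We compute it for circle actions, and we show that the known surjection in even degrees extends neither to arbitrary fixed point sets nor to tori, and cannot in general be made multiplicative.
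\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Consider a Hamiltonian action of a compact Lie group $G$ on a connected symplectic manifold $(M,\sigma)$. Suppose that the momentum map $\J\colon M\to\g^*$ is proper and that $Z:=\J^{-1}(0)$ is not empty. The \emph{symplectic quotient}
\[
\M_0:=Z/G
\]
is then a compact stratified space with symplectic strata \cite{SL}. Kirwan \cite{Kir84} proved that the inclusion $\iota\colon Z\to M$ induces a surjection
\begin{equation}\label{eq:kirwan}
\iota^*\colon H^*_G(M)\longrightarrow H^*_G(Z).
\end{equation}
When $0$ is a regular value, the target is $H^*(\M_0)$, and \eqref{eq:kirwan} is the classical Kirwan map. At a singular value the pull-back $H^*(\M_0)\to H_G^*(Z)$ need be neither injective nor surjective, so \eqref{eq:kirwan} no longer gives a map to any cohomology of the quotient. In this paper we prove Kirwan surjectivity at singular values for the middle perversity intersection cohomology $IH^*(\M_0)$, and we determine how much of it survives for the singular cohomology $H^*(\M_0)$.

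Earlier work has followed two lines. The first concerns intersection cohomology. For quotients of smooth projective varieties, Kirwan \cite{Kir86} defined a map $H^*_G(M)\to IH^*(\M_0)$ by means of a partial desingularization. It is surjective in that setting, see \cite{Kir86,Woo,JKKW}, the proof in \cite{Woo} resting on the decomposition theorem of \cite{BBD}. More recently, Kinjo \cite{Kinjo} proved a decomposition theorem for good moduli spaces of algebraic stacks. For symplectic manifolds, Kiem and Woolf \cite{KW01,KW06} constructed a Kirwan map
\begin{equation}\label{eq:KW}
H^*_G(M)\longrightarrow H^*_G(Z)\longrightarrow IH^*(\M_0)
\end{equation}
from the desingularization of Meinrenken and Sjamaar \cite{MS}, assuming that $G$ is connected and that the generic stabilizer on $Z$ is finite. They conjectured that it is always surjective \cite[Section 3]{KW01}. They proved this for circle actions, see also Lerman and Tolman \cite{LT}, and for actions whose isotropy weights are almost balanced, and they mention work of Tolman pointing to the case of tori. The general case is recorded as open in \cite[Section 1]{DRS}.

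The second line concerns singular cohomology. For $G=S^1$ and compact $M$, Delarue, Ramacher and Schmitt \cite{DRS} studied the \emph{resolution Kirwan map} $\mathcal K\colon H^*_{S^1}(M)\to H^*(\widetilde\M_0)$, where $\beta_0\colon\widetilde\M_0\to\M_0$ is the partial desingularization. Their surjectivity theorem states that
\begin{equation}\label{eq:DRS}
\beta_0^*H^*(\M_0)\subset\im\mathcal K .
\end{equation}
They deduced that there is a linear surjection $H^{\rm ev}_{S^1}(M)\to H^{\rm ev}(\M_0)$ if the fixed point components in $Z$ have no odd cohomology, and showed that there need be none in odd degrees. They left open the case of other groups, the relation with $IH^*(\M_0)$, and the question whether their surjection is multiplicative. For general $G$, Huang \cite{Hua} has since studied a Kirwan map whose target is the cohomology of a restricted Cartan sheaf, and has identified it with \eqref{eq:kirwan} under a retraction hypothesis.\footnote{The introduction of \cite{Hua} describes \eqref{eq:KW} as not surjective in general. Theorem \ref{thm:surj} shows that it is always surjective.}

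Let $\E$ be the derived direct image of the constant sheaf under $EG\times_GZ\to\M_0$, so that $H^*(\M_0;\E)=H_G^*(Z)$. Our first main result, Theorem \ref{thm:dec}, is a decomposition
\[
\E\;\cong\;\bigoplus_S\bigoplus_{j\ge0}\IC_S(\cL_{S,j})[-2j].
\]
Here $S$ runs through the strata of $\M_0$, the $\cL_{S,j}$ are local systems with finite monodromy, and the part with $j=0$ is the intersection complex of $\M_0$. The group may be disconnected and the generic stabilizer may be infinite.

Our second main result, Theorem \ref{thm:surj}, states that there are morphisms from $\E$ to the intersection complex of $\M_0$ which preserve the constant section $1$, and that \emph{every} such morphism induces a surjection
\[
H^*_G(M)\longrightarrow IH^*(\M_0).
\]
This proves the conjecture of Kiem and Woolf. In Theorem \ref{thm:res} we deduce, for every compact $G$, an embedding $\theta\colon IH^*(\M_0)\to H^*(\widetilde\M_0)$ which preserves the intersection pairings and satisfies
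\[
\beta_0^*H^*(\M_0)\;\subset\;\theta\big(IH^*(\M_0)\big)\;\subset\;\im\mathcal K .
\]
The improvement on \eqref{eq:DRS} lies in the middle term, which can be strictly larger than the left one already for $G=S^1$.

For singular cohomology, Theorem \ref{thm:sing} shows that the three natural maps from $H^*(\M_0)$ to $IH^*(\M_0)$, to $H^*_G(Z)$ and to $H^*(\widetilde\M_0)$ have the same kernel $\cN$. The ring $H^*(\M_0)/\cN$ is canonically a quotient of a subring of $H^*_G(M)$, and $\cN$ is the exact obstruction to Kirwan surjectivity for $H^*(\M_0)$. In Section \ref{sec:ex} we compute $\cN$ for circle actions and give three counterexamples. The even degree surjection of \cite{DRS} fails without its hypothesis on the fixed point set. It fails for a two-dimensional torus with isolated fixed points. Finally, even when it exists, there may be no surjection of graded rings.

The difficulty in the proof is a global one. The space $\M_0$ is locally algebraic, so the algebraic theory decomposes $\E$ locally, but a complex which splits locally need not split. We therefore compare $\E$ with a complex which carries a global Lefschetz operator. For a suitable projective manifold $P$ with momentum map $\J_P$, we reduce $M\times P$ with respect to $\J+t\J_P$ and form the nearby cycles $\A$ of these quotients as $t\downarrow0$. The complex $\A$ lives on $\M_0$, and its definition needs neither a complex structure on $M$ nor a map from the perturbed quotients to $\M_0$. Locally it is the direct image of the constant sheaf under a projective morphism. Thus it satisfies the hard Lefschetz theorem, and it splits globally by a criterion of Deligne. In any given range of degrees, $\E$ is a direct summand of $\A$ once $P$ is large enough.

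Approximating a quotient stack by spaces which are proper over its quotient is an established technique in algebraic geometry, see \cite{MR,Pad}. Deriving a global splitting on $\M_0$ from local hard Lefschetz theorems is an idea of Kiem and Woolf \cite{KW01,KW06}, who applied it to a single blow-up. We also use their observation that a splitting of $\E$ implies surjectivity. The new ingredient is the complex $\A$.

\section{Background and setup}

\subsection{Hamiltonian $G$-manifolds and their symplectic quotients}\label{sec:setup}
We keep the assumptions of the introduction. Cohomology has rational coefficients, and everything below holds equally over $\R$. For the surjectivity of \eqref{eq:kirwan} see \cite[Sections 5 and 9]{Kir84}, as well as \cite[Theorem 8.1]{HK} for compact $M$ and \cite[Section 3]{KW01} for proper $\J$. For disconnected $G$ it follows by taking invariants under the group of components. In degree zero it shows that $\M_0$ is connected.

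The \emph{strata} of $\M_0$ are the connected components of the orbit type pieces $Z_{(H)}/G$. By \cite{SL} they form a finite topological stratification, each stratum $S$ is a symplectic manifold, and there is a unique open stratum $\M_0^\top$, which is dense. We write $\dim S=2d_S$ and $\dim\M_0^\top=2d$.

For a unitary representation $V$ of a compact group, $\J_V$ denotes the quadratic momentum map, $\langle \J_V(v),\xi\rangle=\frac12\langle\sqrt{-1}\,\xi v,v\rangle$. We shall use the local normal form of Marle and Guillemin--Sternberg, see \cite[Section 2]{SL}.

\begin{prop}\label{prop:lnf}
Let $z\in Z$ have stabilizer $H$. Choose an $H$-invariant splitting $\g^*=\h^*\oplus\m$, where $\m$ is the annihilator of $\h$. There are a unitary representation $V$ of $H$, called the symplectic slice, and invariant open balls $B_\m\subset\m$ and $B_V\subset V$ about the origin, such that an invariant neighborhood $O$ of $z$ is equivariantly diffeomorphic to $G\times_H(B_\m\times B_V)$, with $z=[1,0,0]$ and
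\[
\J[g,\nu,v]=g\cdot(\nu+\J_V(v)).
\]
\end{prop}

Let $H_\C$ be the complexification of $H$, and let $\pi\colon V\to X_V:=\operatorname{Spec}\C[V]^{H_\C}$ be the affine quotient. By the Kempf--Ness theorem, $\pi$ induces a homeomorphism $\J_V^{-1}(0)/H\to X_V$. It takes the orbit type strata to the Luna strata, which are smooth locally closed subvarieties \cite{Sch}, \cite[Section 2]{Sja}. Hence $(Z\cap O)/G$ is identified, as a stratified space, with a neighborhood of $0\in X_V$. If $V=V^H\oplus V'$ is the orthogonal decomposition, then
\begin{equation}\label{eq:product}
X_V=V^H\times X_{V'},
\end{equation}
and the stratum through the origin is $V^H\times\{0\}$.

\subsection{Equivariant cohomology as a complex of sheaves}
Let $N$ be a $G$-space and $\phi\colon N\to B$ an invariant continuous map, both spaces being locally compact and metrizable. We write $\cC_G(N\to B)$ for the derived direct image of the constant sheaf $\Q$ under $EG\times_GN\to B$. Its hypercohomology over an open set $U$ is $H_G^*(\phi^{-1}U)$. The following properties are standard, compare \cite{BL}.
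\begin{itemize}
\item[(C1)] The construction is contravariant for $G$-maps over $B$ and compatible with direct images in $B$. Classes in $H^*_G(N)$ act on it, and $\cC_G(G\times_HN'\to B)=\cC_H(N'\to B)$.
\item[(C2)] If $\phi$ is proper, the construction commutes with restriction to closed subsets of $B$. In particular, the stalk cohomology at $b$ is $H^*_G(\phi^{-1}b)$.
\item[(C3)] If all stabilizers on $N$ are finite, then $\cC_G(N\to N/G)=\Q_{N/G}$.
\end{itemize}
Here (C2) is proper base change for compact approximations of $EG$, and (C3) follows from it. We put
\[
\E:=\cC_G(Z\to\M_0)
\]
and denote by $\eps\colon\Q_{\M_0}\to\E$ the morphism which induces the pull-back $H^*(\M_0)\to H^*_G(Z)$. A complex on $\M_0$ is called \emph{constructible} if it is bounded below and each cohomology sheaf is locally constant of finite rank on each stratum.

\begin{lem}\label{lem:E}
For every compact $G$-manifold $P$, the complex $\cC_G(Z\times P\to\M_0)$ is constructible. Moreover, $\cH^0(\E)=\Q_{\M_0}$, the sheaves $\cH^j(\E)$ vanish for odd $j$, and each local system $\cH^j(\E)|_S$ has finite monodromy.
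\end{lem}
\begin{proof}
By (C2), the stalk cohomology at the orbit of $z$ is $H^*_H(P)$. In the local normal form, the map $Z\times P\to\M_0$ is a product with $V^H$. This gives constructibility. The stalk cohomology of $\E$ is $H^*(BH)$, which is $\Q$ in degree zero and vanishes in odd degrees. Over $S$, the map $Z\to\M_0$ is a bundle with fiber $G/H$ and structure group $N_G(H)/H$. This compact group acts on $H^*_G(G/H)$ through its finite group of components.
\end{proof}

\subsection{Intersection cohomology and perverse sheaves}
We use the middle perverse $t$-structure on constructible complexes \cite[Section 2.1]{BBD}, with truncations $\ptau_{\le k}$ and cohomology functors $\pH^k$. It is local on $\M_0$, and in the charts $X_V$ it agrees with the algebraic one. It is related to the ordinary $t$-structure by
\begin{equation}\label{eq:t}
D^{\ge k}\subset{}^p\!D^{\ge k}\subset D^{\ge k-d}.
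\end{equation}
For a local system $\cL$ on a stratum $S$, let $\IC_S(\cL)$ be the intersection complex of $\overline S$, extended by zero to $\M_0$. We normalize it to restrict to $\cL$ in degree zero on $S$, so that $\IC_S(\cL)[d_S]$ is perverse. We put $\IC:=\IC_{\M_0^\top}(\Q)$, whose hypercohomology is $IH^*(\M_0)$. There is a canonical morphism $u\colon\Q_{\M_0}\to\IC$, and by \cite{GM}
\begin{equation}\label{eq:IC}
\End(\IC)=\Q,\qquad\Hom(\Q_{\M_0},\IC)=\Q\,u,\qquad\mathbb D\,\IC\cong\IC[2d],
\end{equation}
where $\mathbb D$ is Verdier duality. The last isomorphism defines the intersection pairing.

We shall need two deep results. The first is part of the decomposition package of \cite[Section 6.2]{BBD}, see also \cite[Section 1.6]{dCM}.

\begin{thm}\label{thm:BBD}
Let $f\colon Y\to X$ be a projective morphism of complex quasi-projective varieties, where $Y$ is irreducible of dimension $e$ and has only finite quotient singularities. Let $\eta$ be the first Chern class of an $f$-ample line bundle. Then each $\pH^k(Rf_*\Q_Y)$ is semisimple, and $\eta^j\colon\pH^{e-j}(Rf_*\Q_Y)\to\pH^{e+j}(Rf_*\Q_Y)$ is an isomorphism for all $j\ge0$.
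\end{thm}

The second is Deligne's criterion \cite{Del}, which holds in any triangulated category with a $t$-structure.

\begin{thm}\label{thm:Del}
Let $\A$ be a bounded object, $e$ an integer, and $\eta\colon\A\to\A[2]$ a morphism such that $\eta^j\colon\pH^{e-j}(\A)\to\pH^{e+j}(\A)$ is an isomorphism for all $j\ge0$. Then there is an isomorphism $\A\cong\bigoplus_k\pH^k(\A)[-k]$ which induces the identity on all $\pH^k$. It can be chosen canonically in terms of $(\A,\eta)$.
\end{thm}

We say that a perverse sheaf on an open set $U\subset\M_0$ \emph{decomposes by supports} if it is a direct sum, over the strata $S$, of intermediate extensions of shifted local systems on $S\cap U$.

\begin{lem}\label{lem:supp}
A perverse sheaf on $\M_0$ which locally decomposes by supports does so globally, and so does each of its direct summands.
\end{lem}
\begin{proof}
An intermediate extension from $S\cap U$ has no non-zero subobject or quotient supported away from $S$. So there are no non-zero morphisms between intermediate extensions from different strata. It follows that the projectors of a decomposition by supports are unique and commute with all endomorphisms. Morphisms of perverse sheaves form a sheaf \cite[Section 2.1]{BBD}, so the local projectors glue. Intermediate extensions from $S$ are characterized by vanishing conditions on stalks and costalks. These conditions are local and pass to direct summands, which gives both claims.
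\end{proof}

\section{Perturbation of the momentum map and the linear model}

\subsection{An auxiliary projective manifold}
Fix an embedding $G\subset\mathrm{SU}(n)$ with $n\ge2$. For an integer $m\ge n$ put
\[
P:=\PP\big(\Hom(\C^m,\C^n)\big)\times\mathrm{Fl}(\C^n),
\]
where $\mathrm{Fl}(\C^n)$ is the manifold of complete flags $F_\bullet$, and let $\mathrm{SL}_n(\C)$ act through $\C^n$. Let $P^\circ\subset P$ be the open set on which the first component has rank $n$. Its complement has complex codimension $m-n+1$.

For integers $a>0$ and $\lambda_1>\dots>\lambda_n$ with $\sum\lambda_j=0$, the line bundle
\[
L:=\mathcal O(a)\boxtimes\bigotimes_{j=1}^n(F_j/F_{j-1})^{-\lambda_j}
\]
is very ample and $\mathrm{SL}_n(\C)$-linearized. It embeds $P$ in $\PP(E)$, where $E=H^0(P,L)^*$ is given an $\mathrm{SU}(n)$-invariant Hermitian metric. The corresponding momentum map for $G$ is
\[
\J_P\colon P\to\g^*,\qquad\J_P(\ell)=\J_E(\hat\ell),
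\]
where $\hat\ell$ is a unit vector on the line $\ell$. Suppose that $\ell$ is fixed by $\xi\in\mathfrak{su}(n)$, and let $\sqrt{-1}\,\xi_1,\dots,\sqrt{-1}\,\xi_n$ be the eigenvalues of $\xi$. Then $\xi$ multiplies $\hat\ell$ by $\sqrt{-1}$ times one of the numbers
\begin{equation}\label{eq:weight}
a\,\xi_i+\sum_j\lambda_j\xi_{w(j)},\qquad 1\le i\le n,\quad w\in S_n.
\end{equation}
If $\xi\in\g$, then $\langle\J_P(\ell),\xi\rangle$ is $-\frac12$ times this number.

For $z\in Z$ with stabilizer $H$ and symplectic slice $V$, we put
\[
W^V:=\{(v,\ell,t)\in V\times P\times[0,\infty)\mid\J_V(v)+t\,\J_P(\ell)|_\h=0\}.
\]
We write $W^V_t\subset V\times P$ for the fiber over $t$, and $W^V_+$ for the open part where $t>0$.

\begin{lem}\label{lem:choice}
For each $m$, the integers $a$ and $\lambda_j$ can be chosen so that
\begin{enumerate}
\item every point of $P^\circ$ is stable for $\mathrm{SL}_n(\C)$;
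\item for every $z\in Z$, the group $H$ acts on $W^V_+$ with finite stabilizers.
\end{enumerate}
\end{lem}
\begin{proof}
We first show that (1) holds whenever $a>(n-1)\sum|\lambda_j|$. Consider a non-trivial one-parameter subgroup of $\mathrm{SL}_n(\C)$ with weights $\xi_1\le\dots\le\xi_n$ on $\C^n$, and put $b=\max|\xi_j|$. The weights add up to zero, so $\xi_1\le-b/(n-1)$. A matrix of rank $n$ has a non-zero component of weight $\xi_1$. Hence for $\ell\in P^\circ$ the smallest weight occurring in $\hat\ell$ is at most
\[
a\,\xi_1+b\sum|\lambda_j|<0 .
\]
By the Hilbert--Mumford criterion \cite[Theorem 2.1]{MFK}, $\ell$ is stable.

For (2), let $\Omega$ be a relatively compact invariant open neighborhood of $Z$. The $G$-manifold $\Omega\times P$ does not depend on $(a,\lambda)$ and has finitely many orbit types. For each conjugacy class of infinite stabilizers, choose a non-zero element $\xi$ in the Lie algebra of a representative. Such a $\xi$ is not a scalar matrix. So the expressions \eqref{eq:weight} for the chosen elements are finitely many non-zero linear forms on the real vector space of pairs $(a,\lambda)$ with $\sum\lambda_j=0$. The inequalities imposed so far define a non-empty open cone in this space. Choose an integral point of the cone at which none of these forms vanishes.

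Now let $(v,\ell)\in V\times P$ have an infinite stabilizer $\Gamma\subset H$. For small $\zeta>0$, the point $([1,0,\zeta v],\ell)$ lies in $\Omega\times P$, and its stabilizer in $G$ is $\Gamma$. Thus the Lie algebra of $\Gamma$ contains a conjugate $\xi$ of one of the chosen elements, and $\langle\J_P(\ell),\xi\rangle\neq0$. On the other hand $\langle\J_V(v),\xi\rangle=0$, since $\xi v=0$. Therefore $(v,\ell)\notin W^V_t$ for all $t>0$.
\end{proof}

From now on $L$ is chosen as in Lemma \ref{lem:choice}, and $\eta\in H^2_G(P)$ is its equivariant first Chern class. Pull-backs of $\eta$ are denoted by the same letter.

\subsection{The linear model}
Fix $z$, $H$ and $V$. Let $R\subset V\times P$ be the semistable locus for $H_\C$ with respect to the pull-back of $L$, and let
\[
f\colon Y:=\operatorname{Proj}\bigoplus_{k\ge0}H^0(V\times P,L^k)^{H_\C}\longrightarrow X_V
\]
be the natural morphism. By geometric invariant theory \cite{MFK}, $Y$ is the good quotient of $R$, the morphism $f$ is projective, and a power of $L$ descends to an $f$-ample line bundle on $Y$.

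\begin{prop}\label{prop:linear}
\begin{enumerate}
\item The complement of $R$ has complex codimension at least $m-n+1$.
\item The variety $Y$ is irreducible, has only finite quotient singularities, and has dimension
\[
e:=\tfrac12\dim M-\dim G+\dim_\C P,
\]
which does not depend on $z$.
\item The map
\[
\h\times W^V_+\to R\times(0,\infty),\qquad(\xi,v,\ell,t)\mapsto\big(\exp(\sqrt{-1}\,\xi)(v,\ell),t\big),
\]
is an $H$-equivariant homeomorphism. It induces a homeomorphism $W^V_+/H\cong Y\times(0,\infty)$ over $X_V\times(0,\infty)$.
\item The map $W^V\to X_V\times[0,\infty)$, $(v,\ell,t)\mapsto(\pi(v),t)$, is proper.
\end{enumerate}
\end{prop}
\begin{proof}
Sections of $L^k$ which are invariant under $\mathrm{SL}_n(\C)$ are invariant under $H_\C$. So $V\times P^\circ\subset R$ by Lemma \ref{lem:choice}(1), and this gives (1).

We use the Kempf--Ness theorem in the following form. An $H_\C$-orbit in $V\times P$ meets $W^V_1$ if and only if it is a closed orbit in $R$, and it then meets $W^V_1$ in a single $H$-orbit. This is \cite[Section 6]{King}, applied to the action of $H_\C\times\C^*$ on $V\oplus E$, with $\C^*$ scaling $E$, and restricted to the product of $V$ with the affine cone over $P$. Moreover, the stabilizer in $H_\C$ of a point of $W_1^V$ is the complexification of its stabilizer in $H$, see \cite[Section 1]{Sja}.

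By Lemma \ref{lem:choice}(2), the closed orbits in $R$ therefore have finite stabilizers. An orbit in $R$ which is not closed would have a closed orbit of smaller dimension in its closure, which is impossible. So all orbits in $R$ are closed and have finite stabilizers, and $Y=R/H_\C$. Now (2) follows from Luna's slice theorem and the formula $\dim M=2(\dim G-\dim H)+\dim_\R V$.

The same facts show that the action map $H_\C\times_HW^V_1\to R$ is bijective. It is a local diffeomorphism, because $W^V_1$ is a regular level set whose normal space at $w$ is $\sqrt{-1}\,\h\cdot w$. By the polar decomposition of $H_\C$, this proves (3) over $t=1$. The scaling $v\mapsto\sqrt t\,v$ commutes with $H_\C$, preserves $R$, and maps $W_1^V$ onto $W^V_t$. It conjugates the map in (3) to the product of its restriction over $t=1$ with the identity of $(0,\infty)$. This proves (3).

Finally, embed $X_V$ in an affine space by homogeneous invariants of positive degree. The components of $(\pi,\J_V)$ are then homogeneous polynomials whose only common zero is $v=0$, so this map is proper. On $W^V$, a bound on $t$ gives a bound on $\J_V(v)$, and (4) follows.
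\end{proof}

\section{The complex of nearby quotients and the decomposition theorem}

\subsection{The complex of nearby quotients}
We now return to $M$ and put
\[
W:=\{(p,\ell,t)\in M\times P\times[0,\infty)\mid\J(p)+t\,\J_P(\ell)=0\}.
\]
Let $W_+$ be the open part where $t>0$. Its complement is $W_0=Z\times P$. For fixed $t>0$, the quotient by $G$ of the fiber of $W$ is a symplectic quotient of $M\times P$. Let $\rho\colon W_0/G\to\M_0$ be the projection, which is proper.

\begin{definition}
The \emph{complex of nearby quotients} is
\[
\A:=R\rho_*\big(\cC_G(W_+\to W/G)|_{W_0/G}\big).
\]
\end{definition}

If we replace $W_+$ by $W$ in this formula, we obtain by (C2) the complex
\[
\E_P:=\cC_G(Z\times P\to\M_0).
\]
Restriction from $W$ to $W_+$ thus defines a morphism $c\colon\E_P\to\A$. The class $\eta$ defines a morphism $\eta\colon\A\to\A[2]$. Both are defined on all of $\M_0$.

\begin{prop}\label{prop:local}
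\begin{enumerate}
\item In the chart $X_V$ about any point of $\M_0$, the complex $\A$ is isomorphic to $Rf_*\Q_Y$, and $\eta$ acts as a positive multiple of the first Chern class of an $f$-ample line bundle.
\item The complex $\A$ is bounded and constructible.
\item The morphism $c$ induces isomorphisms $\cH^j(\E_P)\cong\cH^j(\A)$ for $j\le2(m-n)$.
\end{enumerate}
\end{prop}
\begin{proof}
\emph{Step 1: reduction to the linear model.} In the notation of Proposition \ref{prop:lnf}, a point $([g,\nu,v],g\ell,t)$ belongs to $W$ if and only if
\[
(v,\ell,t)\in W^V\qquad\text{and}\qquad\nu=-t\,\pr_\m\J_P(\ell).
\]
Choose $\delta_0>0$ so small that the second equation forces $\nu\in B_\m$ whenever $t<\delta_0$. The open subset of $W$ defined by $p\in O$ and $t<\delta_0$ is then equivariantly homeomorphic to
\[
G\times_H\{(v,\ell,t)\in W^V\mid v\in B_V,\ t<\delta_0\},
\]
compatibly with $t$ and with the maps to $P$. This subset is a neighborhood of $(Z\cap O)\times P$, so it determines $\E_P$, $\A$, $c$ and $\eta$ over $(Z\cap O)/G$. By (C1), we may therefore replace $(G,M,W)$ by $(H,V,W^V)$, and $\M_0$ by $X_V$.

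Put $B:=X_V\times[0,\infty)$ and identify $X_V$ with $X_V\times\{0\}$. The map $W^V/H\to B$ is proper by Proposition \ref{prop:linear}(4), and over $X_V$ it restricts to $\rho$. Proper base change gives
\begin{equation}\label{eq:bc}
\E_P=\cC_H(W^V\to B)|_{X_V},\qquad\A=\cC_H(W^V_+\to B)|_{X_V},
\end{equation}
and $c$ is still the restriction morphism.

\emph{Step 2: proof of (1) and (2).} Let $i\colon X_V\times(0,\infty)\to B$ be the inclusion. By (C3) and Proposition \ref{prop:linear}(3),
\[
\cC_H(W^V_+\to B)=Ri_*R(f\times\id)_*\Q=Ri_*\,\pr_1^*Rf_*\Q_Y .
\]
Since intervals are acyclic, the restriction of this complex to $X_V$ is $Rf_*\Q_Y$. If $L^k$ descends to the $f$-ample bundle $L'$ on $Y$, then $\eta$ corresponds to the pull-back of $\frac1kc_1(L')$ to $Y\times(0,\infty)$. This proves (1).

With respect to \eqref{eq:product}, $f$ is the product of the identity of $V^H$ with the analogous morphism for $V'$. So the cohomology sheaves of $\A$ are constant of finite rank along the stratum through the center of the chart. The center is arbitrary and $\M_0$ is compact, so (2) follows.

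\emph{Step 3: proof of (3).} It suffices to consider the stalk at $0\in X_V$. This point has a basis of open neighborhoods $U$ such that $\widetilde U:=\pi^{-1}(U)$ is stable under $v\mapsto\zeta v$ for $0\le\zeta\le1$. For such $U$ and for $\delta>0$, consider the inclusions of $H$-spaces
\[
\begin{CD}
W^V_+\cap\big(\widetilde U\times P\times(0,\delta)\big)@>>>W^V\cap\big(\widetilde U\times P\times[0,\delta)\big)\\
@VVV@VVV\\
\big(R\cap(\widetilde U\times P)\big)\times(0,\delta)@>>>\widetilde U\times P\times[0,\delta).
\end{CD}
\]
By \eqref{eq:bc}, the map induced by $c$ on stalk cohomology is the direct limit of the maps induced on $H^*_H$ by the top arrow.

The left arrow is an equivariant homotopy equivalence, by Proposition \ref{prop:linear}(3) and the $H_\C$-invariance of $\widetilde U$. So is the right arrow, because $(v,\ell,t)\mapsto(\zeta v,\ell,\zeta^2t)$ retracts both spaces onto $\{0\}\times P\times\{0\}$. Up to homotopy, the bottom arrow is the inclusion into the complex manifold $\widetilde U\times P$ of the complement of a closed analytic subset of codimension at least $m-n+1$. It therefore induces isomorphisms on $H^j$ for $j\le2(m-n)$. By the spectral sequence of the Borel construction, it does so on $H^j_H$ in the same range. The same then holds for the top arrow.
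\end{proof}

\begin{cor}\label{cor:A}
There is an isomorphism $\A\cong\bigoplus_k\pH^k(\A)[-k]$ on $\M_0$, and each $\pH^k(\A)$ decomposes by supports.
\end{cor}
\begin{proof}
Whether $\eta^j\colon\pH^{e-j}(\A)\to\pH^{e+j}(\A)$ is an isomorphism can be checked locally. It is one by Proposition \ref{prop:local}(1) and Theorem \ref{thm:BBD}, since $e$ is the same in all charts. Theorem \ref{thm:Del} gives the first claim.

By Proposition \ref{prop:local}, $Rf_*\Q_Y$ is constructible for the Luna stratification near $0\in X_V$. It is so everywhere, because positive scalars act on $Y$ and $X_V$ and preserve the strata. Hence the simple summands of the semisimple perverse sheaf $\pH^k(Rf_*\Q_Y)$ are intermediate extensions from Luna strata. Thus $\pH^k(\A)$ locally decomposes by supports, and Lemma \ref{lem:supp} applies.
\end{proof}

\subsection{The decomposition theorem}
We can now prove our first main result.

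\begin{thm}\label{thm:dec}
There are local systems $\cL_{S,j}$ of finite rank and with finite monodromy on the strata $S$ of $\M_0$ such that
\begin{equation}\label{eq:dec}
\E\cong\IC\oplus\bigoplus_S\bigoplus_{j\ge1}\IC_S(\cL_{S,j})[-2j].
\end{equation}
The inclusion $s\colon\IC\to\E$ of the first summand can be normalized so that $s\circ u=\eps$.
\end{thm}
\begin{proof}
First, $\E$ is a direct summand of $\E_P$. Indeed, $EG\times_G(Z\times P)\to EG\times_GZ$ is a bundle with compact, connected, oriented fiber $P$. Pull-back gives a morphism $\E\to\E_P$. Multiplication by $\eta^{\dim_\C P}$, followed by integration over the fiber, gives a morphism $\E_P\to\E$. Their composite is multiplication by the degree of $L$, which is not zero.

Fix an integer $k$, and choose $m\ge n$ with $2(m-n)>k$. By Proposition \ref{prop:local}(3), the cone of $c$ lies in $D^{\ge k+1}$, and hence in ${}^p\!D^{\ge k+1}$ by \eqref{eq:t}. So $c$ induces an isomorphism $\ptau_{\le k}\E_P\cong\ptau_{\le k}\A$. Consequently the morphism
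\begin{equation}\label{eq:trunc}
\ptau_{\le k}\E\longrightarrow\pH^k(\E)[-k]
\end{equation}
is a retract of the corresponding morphism for $\A$. The latter has a section by Corollary \ref{cor:A}, so \eqref{eq:trunc} has one. Composing it with $\ptau_{\le k}\E\to\E$, we obtain a morphism $\pH^k(\E)[-k]\to\E$ which induces the identity on $\pH^k$. Moreover $\pH^k(\E)$ is a direct summand of $\pH^k(\A)$, so it decomposes by supports by Lemma \ref{lem:supp}.

Now add up these morphisms for all $k$, where $m$ may depend on $k$. By \eqref{eq:t}, only finitely many summands contribute to any given degree. The morphism
\[
\bigoplus_k\pH^k(\E)[-k]\longrightarrow\E
\]
is an isomorphism on all perverse cohomology sheaves. Its cone is therefore in ${}^p\!D^{\ge k}$ for all $k$, and vanishes by \eqref{eq:t}.

Thus $\E$ is a direct sum of complexes $\IC_S(\cL)[-i]$. For each non-zero summand, $\cL$ is a direct summand of $\cH^i(\E)|_S$. By Lemma \ref{lem:E}, $i$ is even and non-negative, and $\cL$ has finite monodromy. The sheaf $\cH^0(\E)=\Q_{\M_0}$ is indecomposable, so exactly one summand has $i=0$. Restriction to $\M_0^\top$ shows that it is $\IC$. Finally, $s\circ u$ is a non-zero element of $\Hom(\Q_{\M_0},\E)=H^0_G(Z)=\Q\,\eps$, so we can rescale $s$ as claimed.
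\end{proof}

\section{Singular Kirwan surjectivity}

\subsection{The surjectivity theorem}
We use the same letter for a morphism of complexes and for the map it induces on hypercohomology. Fix $s$ as in Theorem \ref{thm:dec}.

\begin{definition}
A \emph{Kirwan morphism} is a morphism $r\colon\E\to\IC$ with $r\circ\eps=u$. The associated \emph{Kirwan map} is
\[
\kappa_r:=r\circ\iota^*\colon H^*_G(M)\longrightarrow IH^*(\M_0).
\]
\end{definition}

By \eqref{eq:IC}, the condition says that $r$ induces the identity on $\cH^0$ over $\M_0^\top$. If $0$ is a regular value, then $\eps$ and $u$ are isomorphisms, and $\kappa_r$ is the classical Kirwan map. The map \eqref{eq:KW} of Kiem and Woolf is induced by a morphism $\E\to\IC$ which is the tautological isomorphism over the open stratum \cite[Section 3]{KW01}. It is thus of the form $\kappa_r$, and the following theorem contains their conjecture.

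\begin{thm}\label{thm:surj}
Let $G$ be a compact Lie group and $M$ a connected Hamiltonian $G$-manifold with proper momentum map and non-empty zero level. Then Kirwan morphisms exist. Every Kirwan morphism $r$ satisfies $r\circ s=\id$, and
\[
\kappa_r\colon H^*_G(M)\longrightarrow IH^*(\M_0)
\]
is surjective.
\end{thm}
\begin{proof}
The projection onto the first summand of \eqref{eq:dec} is a Kirwan morphism. If $r$ is any Kirwan morphism, then $r\circ s$ is a scalar by \eqref{eq:IC}. This scalar is $1$, since $r\circ s\circ u=r\circ\eps=u$. Hence $r\colon H^*_G(Z)\to IH^*(\M_0)$ is onto, and so is $\iota^*$ by \eqref{eq:kirwan}.
\end{proof}

\subsection{The resolution Kirwan map}
By a \emph{resolution} we mean a compact $G$-manifold $\widetilde Z$ with finite stabilizers, together with a continuous $G$-map $\beta\colon\widetilde Z\to Z$, subject to two conditions. The orbifold $\widetilde\M_0:=\widetilde Z/G$ is oriented and of dimension $2d$. The induced map $\beta_0\colon\widetilde\M_0\to\M_0$ is an orientation preserving homeomorphism over some non-empty open set $U\subset\M_0^\top$.

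The strict transform used in \cite[Section 3]{DRS} for $G=S^1$ is a resolution. So is the partial desingularization of \cite{MS} when the generic stabilizer is finite, with the blow-down maps of \cite[Sections 2 and 3]{KW01}. As in \cite{DRS}, the \emph{resolution Kirwan map} is
\[
\mathcal K\colon H^*_G(M)\xrightarrow{\ \iota^*\ }H^*_G(Z)\xrightarrow{\ \beta^*\ }H^*_G(\widetilde Z)=H^*(\widetilde\M_0).
\]

\begin{thm}\label{thm:res}
For every resolution, the map $\theta:=\beta^*\circ s\colon IH^*(\M_0)\to H^*(\widetilde\M_0)$ is injective, preserves the intersection pairings, and satisfies $\theta\circ u=\beta_0^*$. One has
\[
\beta_0^*H^*(\M_0)\subset\theta\big(IH^*(\M_0)\big)\subset\im\mathcal K .
\]
If $\theta^\vee\colon H^*(\widetilde\M_0)\to IH^*(\M_0)$ is the adjoint of $\theta$, then $\theta^\vee\circ\mathcal K$ is a Kirwan map, and is therefore surjective.
\end{thm}
\begin{proof}
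By (C1) and (C3), pull-back by $\beta$ is a morphism $\beta^*\colon\E\to R\beta_{0*}\Q$. So $\theta$ is induced by a morphism $\IC\to R\beta_{0*}\Q$, and $\theta\circ u=\beta^*\circ\eps=\beta_0^*$. In particular, $\theta$ is the identity of $\Q_U$ over $U$.

An oriented orbifold is an oriented rational homology manifold, and $\beta_0$ is proper. Hence $\mathbb D\,R\beta_{0*}\Q\cong R\beta_{0*}\Q[2d]$. By \eqref{eq:IC}, the Verdier dual of $\theta$ is then a morphism $\theta^\vee\colon R\beta_{0*}\Q\to\IC$. It induces the adjoint map on hypercohomology, and it too is the identity over $U$. The scalar $\theta^\vee\circ\theta\in\End(\IC)$ is therefore $1$. It follows that $\theta$ is injective and preserves the pairings.

The first inclusion follows from $\theta\circ u=\beta_0^*$. The second holds because $\im\mathcal K=\beta^*H^*_G(Z)$ by \eqref{eq:kirwan}. Finally, $r:=\theta^\vee\circ\beta^*$ satisfies $r\circ\eps=\theta^\vee\circ\theta\circ u=u$, and $\kappa_r=\theta^\vee\circ\mathcal K$.
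\end{proof}

\subsection{Consequences and remarks}
Taking hypercohomology in \eqref{eq:dec} gives the following.

\begin{cor}
For every $k$,
\[
H^k_G(Z)\cong IH^k(\M_0)\oplus\bigoplus_S\bigoplus_{j\ge1}IH^{k-2j}(\overline S;\cL_{S,j}).
\]
In particular $\dim IH^k(\M_0)\le\dim H^k_G(M)$. If $G$ is connected and $H^{\rm odd}(M)=0$, then $IH^{\rm odd}(\M_0)=0$.
\end{cor}

For the last statement, note that the spectral sequence of $EG\times_GM\to BG$ is then concentrated in even degrees.

\begin{rem}
Kirwan morphisms need not be unique, but one can be chosen naturally. Fix $P$ and $L$. By Proposition \ref{prop:local}(3) we have $\cH^0(\A)=\Q$, so the summand of $\pH^d(\A)[-d]$ belonging to $\M_0^\top$ is $\IC$. With Deligne's canonical splitting, the composite
\[
\E\longrightarrow\E_P\xrightarrow{\ c\ }\A\longrightarrow\pH^d(\A)[-d]\longrightarrow\IC
\]
is a Kirwan morphism which involves no further choices. The resulting surjection $H^*_G(M)\to IH^*(\M_0)$ commutes with all equivariant symplectomorphisms of $M$ that preserve $\J$.
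\end{rem}

\section{Singular cohomology and its relation to intersection cohomology}

Put
\[
\cN:=\ker\big(u\colon H^*(\M_0)\to IH^*(\M_0)\big).
\]
By the topological invariance of $\IC$ \cite{GM}, this subspace depends only on the topological space $\M_0$. Let $\mathcal B\subset H^*_G(M)$ be the subring of classes whose restriction to $Z$ is pulled back from $\M_0$.

We say that \emph{Kirwan surjectivity holds for singular cohomology in degree $k$} if there is a linear map $H^k_G(M)\to H^k(\M_0)$ which sends $\alpha$ to $\gamma$ whenever $\iota^*\alpha=\eps(\gamma)$. This property characterizes the classical Kirwan map at a regular value. By \eqref{eq:kirwan}, any map which has it is surjective.

\begin{thm}\label{thm:sing}
\begin{enumerate}
\item The kernel of $\eps\colon H^*(\M_0)\to H^*_G(Z)$ is $\cN$. So is the kernel of $\beta_0^*\colon H^*(\M_0)\to H^*(\widetilde\M_0)$, for every resolution. In particular, $\cN$ is an ideal.
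\item All Kirwan maps have the same restriction to $\mathcal B$. It is a surjective ring homomorphism $\mathcal B\to H^*(\M_0)/\cN\subset IH^*(\M_0)$.
\item Kirwan surjectivity holds for singular cohomology in degree $k$ if and only if $\cN^k=0$.
\item One has $\cN^k=0$ unless $3\le k\le2d-3$.
\end{enumerate}
\end{thm}
\begin{proof}
We have $\eps=s\circ u$ and $\beta_0^*=\theta\circ u$, where $s$ and $\theta$ are injective on hypercohomology. This proves (1).

If $\iota^*\alpha=\eps(\gamma)$, then $\kappa_r(\alpha)=u(\gamma)$ for every $r$. By (1), $\eps$ identifies the ring $H^*(\M_0)/\cN$ with a subring of $H^*_G(Z)$. Its preimage under the surjective ring homomorphism $\iota^*$ is $\mathcal B$, and (2) follows.

If $\cN^k=0$, compose $\iota^*$ with a left inverse of $\eps$ in degree $k$. Conversely, a map with the required property sends $0$ to every element of $\cN^k$, so $\cN^k=0$. This proves (3).

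By Theorem \ref{thm:dec} and Lemma \ref{lem:E}, we have $\cH^0(\IC)=\Q_{\M_0}$ and $\cH^1(\IC)=0$. So the cone of $u$ is $\tau_{\ge2}\IC$. For $j\geq 2$, the support axiom says that $\cH^j(\IC)$ is supported in real dimension at most $2(d-j-1)$. Hence $H^i(\M_0;\tau_{\ge2}\IC)=0$ unless $2\le i\le2d-4$. Since $\cN^k$ is a quotient of $H^{k-1}(\M_0;\tau_{\ge2}\IC)$, we obtain (4).
\end{proof}

Part (1) is the symplectic counterpart of the fact that, for a projective variety, the kernels of the maps to intersection cohomology and to the cohomology of a resolution both consist of the classes of lower weight. Example \ref{ex:spheres} shows that the range in (4) is sharp.

\section{Circle actions and products of spheres}\label{sec:ex}

For circle actions, $\cN$ can be read off from the fixed points. We do not have such a formula in higher rank. Let $G=S^1$, write $H^*(BS^1)=\Q[x]$, and let $\mathcal F_0$ be the set of components of $M^{S^1}$ contained in $Z$. Restricting to these components and discarding the terms without $x$ defines maps
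\[
\res^k\colon H^k_{S^1}(M)\longrightarrow\bigoplus_{F\in\mathcal F_0}\bigoplus_{j\ge1}H^{k-2j}(F)\,x^j .
\]

\begin{prop}\label{prop:circle}
For $G=S^1$ one has
\[
\cN^k\cong\coker\res^{k-1},\qquad H^k(\M_0)/\cN^k\cong\iota^*(\ker\res^k).
\]
Thus Kirwan surjectivity holds for singular cohomology in degree $k$ if and only if $\res^{k-1}$ is onto.
\end{prop}
\begin{proof}
By (C2) and (C3), $\eps$ is an isomorphism away from the components $F\in\mathcal F_0$, and $\E|_F=\bigoplus_{j\ge0}\Q_F[-2j]$. The cone of $\eps$ is therefore $\bigoplus_F\bigoplus_{j\ge1}\Q_F[-2j]$. This gives the exact sequence
\[
\cdots\to H^k(\M_0)\xrightarrow{\ \eps\ }H^k_{S^1}(Z)\to\bigoplus_{F\in\mathcal F_0}\bigoplus_{j\ge1}H^{k-2j}(F)\,x^j\to H^{k+1}(\M_0)\to\cdots .
\]
The composite of $\iota^*$ with the middle arrow is $\res^k$. Now apply \eqref{eq:kirwan} and Theorem \ref{thm:sing}.
\end{proof}

If the components $F$ have no odd cohomology, the target of $\res^{k-1}$ vanishes for even $k$, and we recover the even degree surjection of \cite[Section 5.3]{DRS}. The following examples show the limits of that result.

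\begin{example}\label{ex:spheres}
For $q\ge2$, let $S^1$ rotate $M_q:=(S^2)^{2q}$ diagonally, with the sum of the height functions as momentum map. Denote the quotient by $X_q$. The fixed points in $Z$ correspond to the $\binom{2q}q$ vectors $y\in\{\pm1\}^{2q}$ with $\sum y_i=0$. The ring $H^*_{S^1}(M_q)$ is generated by $x$ and by $2q$ further classes of degree two, which restrict to $y_ix$ at the point $y$.

So the image of $\res^2$ is spanned by the functions $1,y_1,\dots,y_{2q}$ on the set of these vectors. In a linear relation among these functions, exchanging two opposite signs shows that all $y_i$ have the same coefficient. The only relation is thus $\sum y_i=0$, and $\res^2$ has rank $2q$. Since $H^3_{S^1}(M_q)=0$, Proposition \ref{prop:circle} gives
\[
H^3(X_q)=\cN^3,\qquad\dim H^3(X_q)=\binom{2q}q-2q .
\]
For $q=2$ this dimension is $2$. That it is not zero was shown in \cite[Section 7]{DRS}.

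For $d\geq3$, multiply $M_2$ by a symplectic torus of dimension $2d-6$ with trivial action. The quotient has dimension $2d$, and by the K\"unneth formula $\cN^k\neq0$ for every $k$ with $3\le k\le2d-3$.
\end{example}

\begin{example}
Let $\Sigma_g$ be a closed oriented surface of genus $g$ with trivial action. The quotient of $M_2\times\Sigma_g$ is $X_2\times\Sigma_g$, whose fourth Betti number is at least $4g$. On the other hand,
\[
H^4_{S^1}(M_2\times\Sigma_g)\cong H^4_{S^1}(M_2)\oplus H^2_{S^1}(M_2)
\]
does not depend on $g$. For large $g$ there is no linear surjection in degree four. So the hypothesis on the fixed point components in \cite{DRS} cannot be dropped.
\end{example}

\begin{example}
The torus $T^2$ acts on $M_4\times M_4$ with isolated fixed points and with quotient $X_4\times X_4$. By Example \ref{ex:spheres}, the sixth Betti number of the quotient is at least $62^2=3844$. The equivariant cohomology is generated by $18$ classes of degree two, so its dimension in degree six is at most $\binom{20}3=1140$. Hence there is no even degree surjection for tori in general, even if the fixed points are isolated.
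\end{example}

\begin{example}
Let $S^1$ act on $\C\PP^4$ with weights $(1,1,0,-1,-1)$ and with the standard momentum map. There is a single fixed point in $Z$. The invariants $z_0z_3$, $z_0z_4$, $z_1z_3$, $z_1z_4$ and $z_2^2$ identify $\M_0$ with the projective cone over $\C\PP^1\times\C\PP^1$. This is the Thom space of a complex line bundle over $\C\PP^1\times\C\PP^1$, so its Betti numbers are $1,0,1,0,2,0,1$. In particular $\cN=0$ by Theorem \ref{thm:sing}(4), and there is a linear surjection $H^*_{S^1}(\C\PP^4)\to H^*(\M_0)$ in all degrees.

However, $H^*_{S^1}(\C\PP^4)$ is generated in degree two. The ring $H^*(\M_0)$ is not, since $\dim H^2(\M_0)=1$ and $\dim H^4(\M_0)=2$. So there is no surjection of graded rings. This answers the question raised at the end of \cite[Section 5.3]{DRS} in the negative.

Moreover, Poincar\'e duality gives
\[
\dim IH^2(\M_0)=\dim IH^4(\M_0)\ge2>\dim H^2(\M_0).
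\]
The first inclusion in Theorem \ref{thm:res} is therefore strict in this example.
\end{example}

\end{document}
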